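\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\dd}{\mathrm d}

\begin{document}
\title{Integrability of symplectic maps with polar singularities in any number of degrees of freedom}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Liouville--Arnold theorem for rational symplectic and Poisson maps with rational first integrals, in any dimension. No compactness, completeness of flows or confinement of singularities is assumed. On a generic level set, a birational change of variables removes all singularities of the map, and an iterate becomes a finite lift of a translation in a commutative algebraic group. Generic real level sets of finite measure therefore carry quasi-periodic motion. We also show that the degree of the $n$th iterate is of exact order $1$, $n$ or $n^2$. This proves, for rational integrals and brackets, the conjecture that Liouville integrability implies zero algebraic entropy.
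\end{abstract}

\section{Introduction}

The discrete Liouville theorem \cite{Ma,Ve,BRST} says that a symplectic diffeomorphism with a complete set of integrals in involution acts by translations on its compact regular level sets. Most explicit integrable maps, however, are rational and have poles. The map is then not defined on the whole level set, the Hamiltonian flows of the integrals need not be complete, and the theorem does not apply.

Ogawa \cite{Og} studied this difficulty for $x_{n+1}+x_{n-1}=f(x_n)$, with $f$ continuous or rational. His result is that, given a first integral, the motion on a generic level curve of finite invariant measure reduces to rotations. His argument joins the ends of the curve at infinity, which is special to dimension one. He left open the problem of a Liouville--Arnold theorem in more degrees of freedom.

The same difficulty underlies a question about the algebraic entropy $\lim n^{-1}\log\deg T^n$ of a rational map $T$ \cite{BV}. Liouville integrability is conjectured to force zero entropy; see \cite[section 3]{FH}. Bellon \cite{Be} proved that the entropy vanishes when the level sets are curves. He also treated level sets which are assumed to be abelian varieties on which the map is a translation; for families of abelian varieties see also \cite{FK}. On surfaces, a birational map of zero entropy has bounded, linear or quadratic degree growth \cite{Gi,DF}. In dimension $d\ge3$ faster polynomial growth occurs, and Hu \cite{Hu} has recently bounded it by $O(n^{2(d-1)})$, assuming zero entropy. For integrable rational symplectic maps of any dimension, Casale and Roques \cite{CR} proved an infinitesimal result: the Lie algebra of the Malgrange groupoid is commutative. Finally, Gubbiotti, Joshi, Tran and Viallet \cite{GJTV} reported four-dimensional maps with two integrals and cubic or exponential growth. They conjectured that the exponential ones fail the hypotheses of the discrete Liouville theorem.

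We prove the following for every Liouville integrable rational map whose bracket and integrals are rational.
\begin{itemize}
\item On a generic level set the singularities can be removed, and an iterate covers a translation of a commutative algebraic group (theorem \ref{thm:main}).
\item On each component of a generic real level set, the motion is either quasi-periodic or escaping. If the measure is finite, it is quasi-periodic (theorem \ref{thm:real}). This solves Ogawa's problem for rational data.
\item $\deg T^n$ is of exact order $1$, $n$ or $n^2$, whatever the dimension (theorem \ref{thm:deg}).
\end{itemize}
Like \cite{CR}, we start from the commuting frame which the integrals induce on a level set. We do not try to complete its flows. Instead, we integrate the dual closed forms to a map $\alpha$ into an algebraic group of the smallest possible dimension. Minimality then forces $\alpha\circ T-\alpha$ to be constant.

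Section 2 introduces the class of maps through an example. Section 3 constructs the invariant forms and the group. Section 4 contains the main theorems and their proofs, and section 5 discusses their scope. In the appendix we prove the conjecture of \cite{GJTV} for rational structures, with an explicit restriction on the parameter of one of its two maps.

\section{Rational integrability}

\subsection{Typical example}

The equation $x_{n+1}+x_{n-1}=1/x_n$, taken from \cite{Og}, shows what to expect. The map $T(x,y)=(y,1/y-x)$ sends $w=xy$ to $1-w$, so $I=w(1-w)$ is a first integral. A generic level set consists of two hyperbolas, which $T$ exchanges. The Hamiltonian vector field of $I$ and its dual form on the level set are
\[
V=(1-2w)(x\partial_x-y\partial_y),\qquad \omega=\frac{\dd x}{(1-2w)x}.
\]
On each hyperbola, $\omega$ is the pull-back of an invariant form on the multiplicative group $\Gm$ by the function $x$. The second iterate is a translation in that group:
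\begin{equation}\label{eq:ex}
T^{2n}(x,y)=(a^nx,a^{-n}y),\qquad a=\frac{1-w}{w}.
\end{equation}
The degree grows linearly, because the degree of $a^n$ does.

In general a level set need not be birational to a group. The identity map with $I=y^2+x^6$, for instance, has level curves of genus two. We must therefore allow the group to be larger than the level set.

\subsection{Definition}

Let $X$ be an irreducible complex variety of dimension $d$, for example $\C^d$, and let $K=\C(X)$. Rational vector fields are derivations of $K$. A dominant rational map $T:X\dashrightarrow X$ is \emph{rationally integrable} if, for some $1\le r\le d$, there are $I_1,\dots,I_{d-r}\in K$ and rational vector fields $V_1,\dots,V_r$ such that
\begin{enumerate}
\item the $I_j$ are algebraically independent, and the $V_i$ are linearly independent over $K$;
\item $V_iI_j=0$ and $[V_i,V_l]=0$;
\item $T^*I_j=I_j$ and $V_i\circ T^*=T^*\circ V_i$.
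\end{enumerate}
This is the rational, discrete form of Bogoyavlenskij's notion \cite{Bo}; see \cite{Ya} for diffeomorphisms.

We call $T$ \emph{Liouville integrable} if it preserves a rational Poisson bracket of generic rank $2r>0$ and has $d-r$ independent rational first integrals in involution. The symplectic case is $d=2r$.

A Liouville integrable map is rationally integrable. Indeed, the Hamiltonian fields $\{\,\cdot\,,I_j\}$ commute with each other and with $T^*$, and they annihilate the integrals. The Poisson tensor has a kernel of dimension $d-2r$, so at least $(d-r)-(d-2r)=r$ of these fields are independent. The non-commutatively integrable maps of \cite{CR} are rationally integrable for the same reason.

\section{Invariant forms on level sets and algebraic groups}

Let $T$ be rationally integrable. The $V_i$ form a rational frame along the level sets of $I=(I_1,\dots,I_{d-r})$. Let $\omega_1,\dots,\omega_r$ be the dual 1-forms on the level sets. They are $T$-invariant, and they are closed because
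\[
\dd\omega_i(V_j,V_l)=-\omega_i([V_j,V_l])=0 .
\]
On a real level set $I=c$ they define the invariant measure
\begin{equation}\label{eq:mu}
\mu_c=|\omega_1\wedge\dots\wedge\omega_r| .
\end{equation}
For an area-preserving map of the plane, this is the measure $\dd s/|\mathrm{grad}\,I|$ of \cite{Og}.

We treat real level sets and the generic level set together. Let $k$ be $\R$ or a finitely generated extension of $\C$. In both cases the algebraic closure $\bar k$ is isomorphic to $\C$ as a field. A \emph{flat triple} $(Y,\omega,S)$ over $k$ consists of
\begin{itemize}
\item a geometrically irreducible $k$-variety $Y$ of dimension $r$;
\item closed rational 1-forms $\omega_1,\dots,\omega_r$ on $Y$, linearly independent over $k(Y)$;
\item a dominant rational map $S:Y\dashrightarrow Y$ over $k$ with $S^*\omega_i=\omega_i$.
\end{itemize}

The generic level set gives such a triple. Let $k$ be the algebraic closure of $\C(I)$ in $K$. It is a finite extension of $\C(I)$, and $T^*$ acts on it as an automorphism of some finite order $m$. Since $k$ is algebraically closed in $K$, we have $K=k(Y)$ with $Y$ geometrically irreducible of dimension $r$. The $V_i$ vanish on $k$ and form a basis of the $k$-derivations of $K$. Thus $(Y,\omega,T^m)$ is a flat triple, which we call the \emph{generic triple} of $T$.

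The first lemma is known from the theory of generalized Albanese varieties; compare \cite{Se1,FW}. We derive the form that we need.

\begin{lemma}\label{lem:alb}
For any flat triple there are a connected commutative algebraic group $G$, a rational map $\alpha:Y\dashrightarrow G$ and invariant 1-forms $\eta_i$ on $G$, all defined over $k$, such that $\alpha^*\eta_i=\omega_i$ for all $i$.
\end{lemma}

\begin{proof}
We first work over $\bar k\cong\C$. Let $U\subset Y$ be a smooth affine open set on which the $\omega_i$ are regular. We use three standard facts.
\begin{itemize}
\item The quasi-Albanese morphism $U\to J$, with $J$ semi-abelian, induces an isomorphism on $H^1(\,\cdot\,,\C)$ \cite{Ii}.
\item There is a commutative extension $J^\natural$ of $J$ by a vector group, the universal vector extension, such that every class in $H^1(J^\natural,\C)=H^1(J,\C)$ is represented by an invariant form on $J^\natural$ \cite[10.1]{De}.
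\item A closed regular 1-form on $U$ with zero class in $H^1(U,\C)$ is the differential of a regular function \cite{Gr}.
\end{itemize}
Since $U$ is affine, torsors over $U$ under a vector group are trivial. So $U\to J$ lifts to a morphism $\beta:U\to J^\natural$. The three facts give $\omega_i=\beta^*\theta_i+\dd u_i$, with $\theta_i$ invariant and $u_i$ regular. Take $G=J^\natural\times\Ga^r$, $\alpha=(\beta,u_1,\dots,u_r)$ and $\eta_i=\theta_i+\dd t_i$, where $t_i$ are the coordinates of $\Ga^r$.

These data are defined over a finite Galois extension $k'$ of $k$. Replace $G$ by its Weil restriction to $k$. Over $k'$ this is the product $\prod_\gamma G^\gamma$ of the Galois conjugates of $G$. The map $(\alpha^\gamma)_\gamma$ and the forms $[k':k]^{-1}\sum_\gamma\mathrm{pr}_\gamma^*\eta_i^\gamma$ are defined over $k$. They have the required property, since $(\alpha^\gamma)^*\eta_i^\gamma=\omega_i$ for each $\gamma$.
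\end{proof}

From now on we choose $(G,\alpha,\eta)$ as in lemma \ref{lem:alb} \emph{with $\dim G$ minimal}. The next lemma uses the classical device of passing to the subgroup generated by a subvariety; compare \cite{Ax}.

\begin{lemma}\label{lem:rigid}
If a rational map $\delta:Y\dashrightarrow G$ over $k$ satisfies $\delta^*\eta_i=0$ for all $i$, then it is constant, with value in $G(k)$.
\end{lemma}

\begin{proof}
Let $U\subset Y$ be a smooth dense open set on which $\delta$ is regular. Define
\[
\delta_l:U^{2l}\to G,\qquad (y_1,y_1',\dots,y_l,y_l')\mapsto\sum_{j=1}^l\bigl(\delta(y_j)-\delta(y_j')\bigr).
\]
The closures $B_l$ of the images are geometrically irreducible and defined over $k$. They increase with $l$, so they equal a fixed $B$ for large $l$. Since $B_l+B_l\subset B_{2l}$ and $-B_l=B_l$, the variety $B$ is a connected algebraic subgroup.

An invariant form $\eta$ on a commutative group satisfies $(\phi\pm\psi)^*\eta=\phi^*\eta\pm\psi^*\eta$ for any two maps $\phi,\psi$ into the group. Hence $\delta_l^*\eta_i=0$. For large $l$ the map $\delta_l:U^{2l}\to B$ is dominant, and the characteristic is zero, so $\eta_i|_B=0$. The $\eta_i$ therefore come from invariant forms on $G/B$, and $G/B$ also satisfies lemma \ref{lem:alb}. By minimality $B=0$. So $\delta$ is constant, and its value is defined over $k$ because $\delta$ is.
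\end{proof}

\section{Main theorems}

We first show that a flat triple covers a translation. Applying this over $\R$ gives the real dynamics, and applying it to the generic triple gives the growth of degrees.

\begin{theorem}\label{thm:main}
Let $(Y,\omega,S)$ be a flat triple over $k$. There are a connected commutative algebraic group $G$, a point $a\in G(k)$, a smooth locally closed subvariety $Z\subset G$ with $Z+a=Z$, a smooth variety $W$ birational to $Y$, and a finite \'etale morphism $\alpha:W\to Z$, with the following properties.
\begin{enumerate}
\item[(a)] The $\omega_i$ are pull-backs of invariant forms on $G$. They are regular and independent at every point of $W$.
\item[(b)] $S$ is an automorphism of $W$, and
\begin{equation}\label{eq:lin}
\alpha\circ S^n=\alpha+na\qquad(n\in\Z).
\end{equation}
\item[(c)] Let $H$ be the Zariski closure of $\Z a$. Then $Z+H=Z$. For $z\in Z(\bar k)$, every connected component of $\alpha^{-1}(z+H)$ is isomorphic over $\bar k$ to a commutative algebraic group, on which an iterate of $S$ is a translation.
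\item[(d)] If $S$ has no non-constant rational first integral, then $Z$ is a single coset of $H$.
\end{enumerate}
In particular, every rationally integrable map is birational.
\end{theorem}

\begin{proof}
Take $(G,\alpha,\eta)$ minimal and put $\delta=\alpha\circ S-\alpha$. Then
\[
\delta^*\eta_i=S^*\omega_i-\omega_i=0 .
\]
By lemma \ref{lem:rigid}, $\delta$ is a constant $a\in G(k)$.

Let $\bar Z$ be the closure in $G$ of the image of $\alpha$. Since $S$ is dominant, the translation $t_a$ preserves $\bar Z$. The $r$ forms $\alpha^*\eta_i$ are independent, so $\dim\bar Z=r$ and $k(Y)$ is finite over $k(\bar Z)$. The embedding $S^*:k(Y)\to k(Y)$ restricts to the automorphism $t_a^*$ of $k(\bar Z)$. Hence $S^*k(Y)$ and $k(Y)$ have the same degree over $k(\bar Z)$, and $S$ is birational. For the generic triple this says that $T^m$, and so $T$, is birational.

Let $\tilde Y\to\bar Z$ be the normalization of $\bar Z$ in $k(Y)$. It is a finite morphism, which we again call $\alpha$. By functoriality of normalization, $S$ is an automorphism of $\tilde Y$ covering $t_a$. Let $Z$ be the set of points $z\in\bar Z$ such that
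\begin{itemize}
\item $\bar Z$ is smooth at $z$;
\item the restriction of $\eta_1\wedge\dots\wedge\eta_r$ to $\bar Z$ is non-zero at $z$;
\item $\alpha$ is \'etale at every point above $z$.
\end{itemize}
This set is open, dense and invariant under $t_a$. So $W=\alpha^{-1}(Z)$ satisfies (a) and (b).

The translations preserving both $\bar Z$ and $\bar Z\setminus Z$ form a closed subgroup which contains $a$. Hence $Z+H=Z$. Now identify $\bar k$ with $\C$ and write the identity component of $H$ as $H^0=\C^e/\Lambda$. A component of $\alpha^{-1}(z+H)$ is a connected finite \'etale cover of a coset of $H^0$. It is therefore $\C^e/\Lambda'$, with $l\Lambda\subset\Lambda'\subset\Lambda$ for some $l\ge1$. This is a quotient of the covering $[l]:H^0\to H^0$ by a finite subgroup, so it is an algebraic group. Some iterate of $S$ preserves the component. That iterate covers a translation, so it is one. This proves (c).

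Finally, the composite $W\to G\to G/H$ is $S$-invariant. Under the hypothesis of (d) it is constant, so $Z$ lies in one coset of $H$. By (c), $Z$ is the whole coset.
\end{proof}

Next suppose that $X$, $T$, $I_j$ and $V_i$ are defined over $\R$. Choose a smooth dense Zariski open set $U\subset X$ on which the $I_j$ and $V_i$ are regular, the $\dd I_j$ are independent and the $V_i$ are independent. Choose a dense open set $U'\subset U$ on which $T$ is an open immersion into $U$. Both sets are taken over $\R$.

For $c\in\R^{d-r}$, the level set $L_c=\{x\in U: I(x)=c\}$ is empty or smooth of pure dimension $r$. We call $c$ \emph{generic} if $L_c\cap U'$ is Zariski dense in $L_c$. Since $\dim(U\setminus U')<d$, all $c$ outside a proper algebraic subset are generic. A component of $L_c$ which is not geometrically irreducible has no real points, because $L_c$ is smooth. We discard such components.

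\begin{theorem}\label{thm:real}
Let $T$ be rationally integrable over $\R$, and let $c$ be generic. Then $L_c$ is birational to a smooth real variety $W_c$ on which $T$ is an automorphism and the $V_i$ form a frame. The manifold $W_c(\R)$ agrees with $L_c(\R)$ up to $\mu_c$-null sets and has finitely many connected components.

Let $P$ be one of these components, $m$ its period and $R=T^m|_P$. Exactly one of the following holds.
\begin{enumerate}
\item[(i)] The powers of $R$ are dense in a compact abelian Lie group $\Gamma$ which acts freely on $P$. Some power $R^q$, $q\ge1$, is the time-one map of a complete vector field $\sum\tau_iV_i$ with constant $\tau_i$. The system $(P,\mu_c,R)$ is isomorphic (mod 0) to the product of a rotation of $\Gamma$ and an identity map.
\item[(ii)] Every orbit of $R$ eventually leaves every compact subset of $P$, and $\mu_c(P)=\infty$.
\end{enumerate}
In particular, (i) holds whenever $\mu_c(P)$ is finite.

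Suppose also that no iterate of $T$ has a non-constant rational first integral on the irreducible component of $W_c$ containing $P$. Then $P\cong\R^r/\Lambda$ for a discrete subgroup $\Lambda$, the $V_i$ are the coordinate fields, and $R$ is a translation. In this case $\mu_c(P)$ is finite exactly when $P$ is an $r$-torus.
\end{theorem}

\begin{proof}
As $c$ is generic, $T$ permutes the irreducible components of $L_c$ by birational maps. Let $Y,TY,\dots,T^{l-1}Y$ be a cycle. Apply theorem \ref{thm:main} to $(Y,\omega,S)$ over $\R$, with $S=T^l$. Use $T^j$ to identify a copy $W\times\{j\}$ of $W$ birationally with $T^jY$. Then $T$ becomes the automorphism
\[
(w,j)\mapsto(w,j+1)\quad(j<l-1),\qquad (w,l-1)\mapsto(Sw,0).
\]
Let $W_c$ be the disjoint union of these copies over all cycles. The real points of a proper subvariety form a null set, and the real points of any variety have finitely many connected components. This proves the first assertions.

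The map $R$ is an isometry of the Riemannian metric $\sum\omega_i^2$ on $P$. The isometry group of a connected Riemannian manifold, complete or not, is a Lie group acting smoothly and properly \cite[chapters I and VI]{KN}. Let $\Gamma$ be the closure in this group of $\{R^n:n\in\Z\}$. Its elements preserve the frame $V_i$. An isometry which fixes a point and a frame at that point is the identity, so $\Gamma$ acts freely. By Weil's lemma \cite[theorem 9.1]{HR}, a locally compact group with a dense cyclic subgroup is either compact, or discrete and infinite cyclic.

If $\Gamma\cong\Z$, properness shows that orbits leave compact sets. Moreover, a small open set has pairwise disjoint images, all of the same positive measure. This is (ii).

Suppose that $\Gamma$ is compact. Some $R^q$ lies in its identity component, which is a torus. So $R^q$ is the time-one map of a complete field $\xi$ preserving the $\omega_i$. These forms are closed, so Cartan's formula gives $\dd(\omega_i(\xi))=0$. Thus $\xi=\sum\tau_iV_i$ with constant $\tau_i$. A Borel section of the principal bundle $P\to P/\Gamma$ identifies $P$ with $\Gamma\times P/\Gamma$. By uniqueness of Haar measure, the $\Gamma$-invariant measure $\mu_c$ becomes the product of Haar measure and a measure on $P/\Gamma$. This is (i).

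Under the last hypothesis, $Z$ is a coset of $H$ by theorem \ref{thm:main}(d). The frame on $Z(\R)$ dual to the $\eta_i$ then consists of generators of the action of $H(\R)$, so its fields are complete. The $V_i$ are their lifts under the proper local diffeomorphism $W(\R)\to Z(\R)$, so they are complete too. Their flows define an action of $\R^r$ on $P$ with open orbits. Hence $P\cong\R^r/\Lambda$, and $\mu_c$ is Lebesgue measure. The map $R$ commutes with this action, so it is a translation.
\end{proof}

To state the third theorem we recall degrees and heights. Take $X\subset\PP^N$ normal and projective, and let $\deg F$ be the degree of a prime divisor $F\subset X$. A projective point with coordinates in $K$ has height
\[
h(u_0:\dots:u_s)=\sum_F\deg F\cdot\max_j(-\mathrm{ord}_F\,u_j).
\]
This is a non-negative integer, and it vanishes exactly for constant points. If $x=(x_1,\dots,x_N)$ are affine coordinates on $X$, then
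\[
\deg T^n=h(1:T^{*n}x).
\]
For $X=\PP^d$ this is the common degree of the coprime homogeneous polynomials defining $T^n$. We write $\asymp$ for equality up to positive factors bounded above and below.

\begin{theorem}\label{thm:deg}
If $T$ is rationally integrable, there is $\kappa\in\{0,1,2\}$ such that
\[
\deg T^n\asymp n^\kappa\qquad(n\ge1).
\]
Let $G$ and $a$ belong to the generic triple, and let $\pi:G\to A$ be the maximal abelian variety quotient. Then $\kappa=2$ exactly when $\pi(a)$ has positive N\'eron--Tate height. In particular $\kappa\le1$ if a smooth projective model of the generic level set has no non-zero regular 1-form.
\end{theorem}

The proof uses the following standard facts on heights over $K$ \cite[chapters 3--6]{La}.
\begin{itemize}
\item[(H1)] If $\phi$ is a morphism of embedded quasi-projective $K$-varieties, then $h(\phi(Q))\le C(1+h(Q))$. So $1+h$ is independent of the embedding up to $\asymp$.
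\item[(H2)] A divisor $D$ on a smooth projective $K$-variety has a height $h_D$. Up to $O(1)$ it is additive in $D$, compatible with pull-back, and equal to $h$ for a hyperplane section. If $D$ is effective, we may take $h_D\ge0$ off $D$.
\item[(H3)] If $M$ is a symmetric ample divisor on an abelian variety $A$, the N\'eron--Tate height $\hat h_M=h_M+O(1)$ is non-negative and satisfies $\hat h_M(nQ)=n^2\hat h_M(Q)$.
\item[(H4)] (Lang--N\'eron; see also \cite[theorem 9.15]{Co}.) There are a complex abelian variety $A_0$ and a homomorphism $\tau:(A_0)_K\to A$ with this property: for $Q\in A(K)$, $\hat h_M(Q)=0$ exactly when a positive multiple of $Q$ lies in $\tau(A_0(\C))$.
\end{itemize}
We may replace $K$ by a finite extension. To do so, normalize $X$ in the extension and measure degrees by the pulled-back ample class. This multiplies the heights of $K$-points by a constant.

The next lemma follows the method by which Serre \cite{Se2} obtained a quadratic upper bound over number fields. Over $K$ we need the exact order.

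\begin{lemma}\label{lem:growth}
Let $G$ be a connected commutative algebraic group over $K$, with maximal abelian variety quotient $\pi:G\to A$, and let $a\in G(K)$. Then $1+h(na)\asymp n^\kappa$ for $n\ge1$, with $\kappa\in\{0,1,2\}$. Moreover, $\kappa=2$ exactly when $\pi(a)$ has positive N\'eron--Tate height.
\end{lemma}

\begin{proof}
After a finite extension of $K$, Chevalley's theorem gives $\ker\pi=N_1\times\dots\times N_s$, where each $N_j$ is $\Gm$ or $\Ga$. Put $E_j=G/\prod_{i\ne j}N_i$. Then $G$ is a closed subgroup of $A\times\prod E_j$. By (H1) and the Segre embedding, $1+h$ on $G$ is comparable to $1$ plus the sum of the heights on the factors. For $A$ the lemma is (H3). It therefore suffices to treat an extension $E$ of $A$ by $\Gm$ or $\Ga$, and a point $a\in E(K)$.

Complete each fibre of $E\to A$ to $\PP^1$, as in \cite{Se2}. This gives a $\PP^1$-bundle $\pi:\bar E\to A$ with boundary divisor $D=\bar E\setminus E$. Translations of $E$ extend to $\bar E$ and preserve $D$. The divisor $D$ is ample on the fibres, so $D+\pi^*M$ is ample for a suitable symmetric ample $M$. Hence
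\begin{equation}\label{eq:split}
1+h(na)\asymp 1+h_D(na)+n^2\,\hat h_M(\pi a),\qquad h_D\ge0\ \text{ on }E(K).
\end{equation}

\emph{Fibre $\Gm$.} For $n\ge1$, multiplication by $n$ extends to $\bar E$ through $z\mapsto z^n$ on $\PP^1$, and $[n]^*D=nD$. So $h_D(nQ)=n\,h_D(Q)+O_n(1)$. Tate's limit $\hat h_D(Q)=\lim_l2^{-l}h_D(2^lQ)$ therefore exists and differs from $h_D$ by $O(1)$. It is non-negative on $E(K)$ and satisfies $\hat h_D(nQ)=n\,\hat h_D(Q)$. Now (\ref{eq:split}) reads
\[
1+h(na)\asymp 1+n\,\hat h_D(a)+n^2\,\hat h_M(\pi a),
\]
which proves this case.

\emph{Fibre $\Ga$, with $\hat h_M(\pi a)>0$.} Translation by $a$ preserves $D$, so $h_D(Q+a)=h_D(Q)+O(1)$. Hence $h_D(na)=O(n)$, and (\ref{eq:split}) gives $\kappa=2$.

\emph{Fibre $\Ga$, with $\hat h_M(\pi a)=0$.} By (H4), $e\,\pi(a)=\tau(b)$ for some $e\ge1$ and $b\in A_0(\C)$. Let $A_0^\natural$ be the universal vector extension of $A_0$. Its formation commutes with field extension, so $\tau$ lifts to a homomorphism $\rho:(A_0^\natural)_K\to E$. Choose $\tilde b\in A_0^\natural(\C)$ above $b$. Then $v=ea-\rho(\tilde b)$ lies in $\Ga(K)=K$. For $n=qe+j$ with $0\le j<e$ we have
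\[
na=\rho(q\tilde b)+qv+ja .
\]
The point $q\tilde b$ is constant, so it has height zero. Also $h(1:qv)\le h(1:v)$, since $q\in\C$. By (H1), $h(na)$ is bounded.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:deg}]
We begin with a comparison. Let $u$ and $v$ be finite tuples in $K$, with every $u_i$ algebraic over $\C(v)$. Then there is $C$ such that
\begin{equation}\label{eq:comp}
h(1:\sigma u)\le C\,h(1:\sigma v)
\end{equation}
for every $\C$-embedding $\sigma:K\to K$. To see this, apply $\sigma$ to an equation
\[
u_i^e+c_1(v)u_i^{e-1}+\dots+c_e(v)=0,
\]
where the $c_l$ are rational functions with complex coefficients. Along any prime divisor, the order of the pole of $\sigma u_i$ is at most the largest order of a pole of the $c_l(\sigma v)$. Also $h(1:c_l(\sigma v))\le\deg c_l\cdot h(1:\sigma v)$. Summing over $l$ and $i$ gives (\ref{eq:comp}).

Now apply theorem \ref{thm:main} to the generic triple $(Y,\omega,T^m)$. Embed $G$ in a projective space over $k$. Since $K=k(Y)$, the map $\alpha$ is a point $(1:\alpha_1:\dots:\alpha_s)$ of $G(K)$, after renumbering the coordinates. Put $v=(I_1,\dots,I_{d-r},\alpha_1,\dots,\alpha_s)$. The field $K$ is algebraic over $\C(v)$, because $\alpha$ is generically finite and $k$ is algebraic over $\C(I)$. It is also algebraic over $\C(T^{*j}x)$ for each $0\le j<m$.

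Use (\ref{eq:comp}) in both directions for the tuples $v$ and $T^{*j}x$, with $\sigma=T^{*mn}$. This $\sigma$ fixes $k$, and it sends $\alpha$ to $\alpha+na$ by (\ref{eq:lin}). Therefore
\[
\deg T^{mn+j}\asymp h(1:\sigma v)\asymp 1+h(\alpha+na)\asymp 1+h(na).
\]
The last step is (H1), applied to the translations of $G_K$ by $\alpha$ and $-\alpha$. Lemma \ref{lem:growth} now gives the first two assertions.

If a smooth projective model of $Y$ has no non-zero regular 1-form, its Albanese variety is zero. Then $\pi\circ\alpha$ is constant, and (\ref{eq:lin}) gives $\pi(a)=0$.
\end{proof}

Combining the theorems with section 2.2, we obtain the following.

\begin{corollary}\label{cor}
Let $T$ be a dominant rational symplectic or Poisson map which is Liouville integrable, with rational bracket and rational integrals. Then $T$ is birational, its degree growth is bounded, linear or quadratic, and its algebraic entropy is zero. If the data are real, the motion on every generic real level set of finite measure (\ref{eq:mu}) is quasi-periodic, in the sense of theorem \ref{thm:real}(i).
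\end{corollary}

\section{Discussion}

All three exponents already occur for $x_{n+1}+x_{n-1}=f(x_n)$. We have $\kappa=0$ for $f=0$, $\kappa=1$ for $f=1/x$ by (\ref{eq:ex}), and $\kappa=2$ for a general McMillan map \cite{Du}. Products with identity maps give the same exponents in any number of degrees of freedom. So theorem \ref{thm:deg} is sharp. It also strengthens the entropy test: any growth faster than quadratic, even polynomial growth, excludes rational Liouville integrability.

For $r=1$, a birational map of a curve with a non-constant invariant has finite order. Theorem \ref{thm:real} then says that each return map $R$ is periodic, a rotation of a circle, or a translation of a line. For rational $f$ and $I$ this recovers the reduction to rotations in \cite{Og}, and it also covers level sets of infinite measure. In any dimension, case (i) of the theorem gives pure point spectrum. So the singular continuous spectrum sought in \cite{Og} cannot occur on a generic level set of finite measure of a rationally integrable map.

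Theorem \ref{thm:main} removes singularities on each generic level set. It does not say that the map passes the singularity confinement test \cite{GRP} in the whole phase space. The example of section 2.1 fails that test \cite{Og}, but its singular line lies in the single level set $I=0$.

Rationality is used in an essential way. We make no claim about transcendental first integrals, or about the continuous non-rational $f$ which \cite{Og} also allows.

\appendix
\section{Example}

We apply theorem \ref{thm:deg} to the two maps with exponential growth in \cite{GJTV}. Fix $g\ne0$, the parameter called $\mu$ there, and put
\[
p_n=1+gw_n^2,\qquad u_n=(w_{n+1}-w_{n-1})\,p_n .
\]
In affine coordinates, the maps (P.ii) and (Q.ii) of that paper are the maps $T:(w_0,\dots,w_3)\mapsto(w_1,\dots,w_4)$ defined by
\[
\text{(P.ii)}\quad u_{n+1}=u_{n-1},\qquad\qquad
\text{(Q.ii)}\quad u_{n+1}+u_{n-1}=(\lambda+\lambda^{-1})\,u_n .
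\]
Here $\lambda+\lambda^{-1}$ is the ratio called $\beta/\alpha$ there. The growth rates in \cite{GJTV} are inferred from finitely many degrees, so we prove the lower bound that we need.

\begin{proposition}
Let $T$ be (P.ii), or let $T$ be (Q.ii) with $\lambda^2$ either equal to $1$ or not a root of unity. Then $\deg T^n\ge C\,2^n$ for some $C>0$. Consequently no iterate of $T$ is Liouville integrable, for any rational symplectic or Poisson structure and any rational integrals.
\end{proposition}

\begin{proof}
For (P.ii) put $\lambda=1$. Define $w_n\in\C(t)$ by
\[
w_0=t,\qquad w_1=0,\qquad w_{n+1}=w_{n-1}+\lambda^n/p_n\quad(n\ge1).
\]
By induction, $w_{2j}=t+O(1)$ and $w_{2j+1}=O(t^{-2})$ as $t\to\infty$. So no $p_n$ vanishes identically or has a zero at $t=\infty$. Since $u_n=\lambda^n$, the sequence is an orbit of $T$.

Let $t_0\in\C$ be a zero of some $p_n$ with $n\ge1$, and let $l\ge1$ be the first such index. Then $w_0,\dots,w_l$ are regular at $t_0$. Put $\epsilon=p_l$. We claim that, near $t_0$ and for all $j\ge0$,
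\[
w_{l+2j}=w_l+O(\epsilon^2),\qquad w_{l+2j+1}=\frac{c_j}{\epsilon}+O(1),
\]
where $c_j=\lambda^l(1+\lambda^2+\dots+\lambda^{2j})$. The hypothesis on $\lambda$ gives $c_j\ne0$.

The claim is clear for $j=0$. If it holds for $j$, then $1/p_{l+2j+1}=O(\epsilon^2)$, which gives the first formula for $j+1$. It follows that $p_{l+2j+2}=\epsilon+O(\epsilon^2)$, which gives the second.

Thus, for $n\ge1$, every zero of $p_n$ is a pole of $w_{n+1}$ of the same order. Hence
\[
\deg w_{n+1}\ge\deg p_n=2\deg w_n .
\]
Since $w_2=t+\lambda$, we get $\deg w_n\ge2^{n-2}$ for $n\ge2$.

The map $T^n$ is regular at the generic point of the curve $\gamma(t)=(w_0,\dots,w_3)$, and $w_n$ is a coordinate of $T^n\circ\gamma$. So $\deg w_n\le\deg T^n\cdot\deg\gamma$. This proves the bound, and corollary \ref{cor} gives the last assertion.
\end{proof}

Theorem \ref{thm:deg} excludes rational Liouville integrability for the maps (P.i) and (Q.i) of \cite{GJTV} as well, provided that the cubic growth reported there holds for all $n$. We have not proved that growth rate.

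\end{document}
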